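\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{problem}[proposition]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
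\setlist{itemsep=3pt,topsep=5pt}

\title[Hilbert embeddings and Kwapie\'n's problem]{Uniform Embeddings of Banach Spaces into Hilbert Spaces and Kwapie\'n's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a separable Banach space that is isomorphic to a subspace of $L_p$ for every $0\le p<1$, but not to a subspace of $L_1$ or of any Banach lattice of finite cotype. This solves a problem of Kwapie\'n, and shows that a Banach space can embed uniformly into a Hilbert space without embedding linearly into $L_1$. In dimension $d$, the largest possible gap has order $\log d$.
\end{abstract}
\maketitle

\section{Introduction and main theorems}\label{sec:introduction}

Cheng, Wang and Zhang \cite{CWZ} recently showed that a separable infinite-dimensional Banach space has Property~(H) of Kasparov and Yu \cite{KY} as soon as its unit sphere embeds uniformly into a Hilbert space. This leads back to a basic question of the nonlinear theory: which Banach spaces admit such embeddings? For embeddings of the whole space, Aharoni, Maurey and Mityagin \cite{AMM} reduced the question to a linear one. A separable Banach space embeds uniformly into a Hilbert space if and only if it is isomorphic to a subspace of $L_0$. Randrianarivony \cite{Ran} proved that the same condition characterizes coarse embeddability. Subspaces of $L_1$ satisfy this condition, and Kwapie\'n asked in 1969 whether they are the only Banach spaces that do. In this paper we show that they are not.

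All vector spaces are real. We write $L_p=L_p[0,1]$, and $L_0$ is the space of measurable functions with the topology of convergence in measure. For $0<p\le1$ the functional $\norm f_p^p=\int\abs f^p$ is subadditive. The norm of a Hilbert space is written $\norm{\cdot}_2$. For a separable normed space $E$ and $0<p\le1$, let $c_p(E)$ be the infimum of the numbers $K$ for which some linear map $U:E\to L_p$ satisfies
\[
\norm x\le\norm{Ux}_p\le K\norm x\qquad(x\in E).
\]
Other measure spaces may be used here, since a separable subspace of any $L_p(\mu)$ is isometric to a subspace of $L_p$.

\begin{problem}[Kwapie\'n \cite{Kw}]\label{prob:Kw}
Suppose that a Banach space is isomorphic to a subspace of $L_0$. Must it be isomorphic to a subspace of $L_1$?
\end{problem}

By Nikishin's theorem \cite{Nik}, a Banach subspace of $L_0$ embeds into $L_p$ for every $p<1$, and the answer is positive for spaces of type greater than one; see also \cite{Maurey}. Kalton \cite{Kalton85} proved that a Banach space $X$ embeds into $L_1$ if and only if $\ell_1(X)$ embeds into $L_0$. Koldobsky \cite{Kol} and Kalton and Koldobsky \cite{KK} gave counterexamples to the isometric version of the problem. Andoni, Krauthgamer and Razenshteyn \cite{AKR} met the problem again when they characterized the norms that admit sketches of constant size. To our knowledge, the isomorphic problem has remained open.

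We prove the following.

\begin{theoremA}\label{thm:A}
There is a separable real Banach space $X$ such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $X$ is isomorphic to a subspace of $L_p$ for every $0\le p<1$;
\item $X$ is not isomorphic to a subspace of any Banach lattice of finite cotype, and in particular not to a subspace of $L_1$.
\end{enumerate}
Moreover, $X$ has a subspace $H$ isometric to $\ell_2$ such that $X/H$ is isomorphic to a subspace of $L_1$.
\end{theoremA}

The finite-dimensional subspaces of $X$ are as far from $L_1$ as (i) allows.

\begin{theoremA}\label{thm:B}
There are an absolute constant $c>0$ and constants $K_p<\infty$, $0<p<1$, such that for every $d\ge2$ some $d$-dimensional normed space $E$ satisfies
\[
c_p(E)\le K_p\quad(0<p<1),\qquad c_1(E)\ge c\log d.
\]
Conversely, if $\dim E=d\ge2$ and $c_p(E)\le K$ for some $0<p<1$, then $c_1(E)\le C(p,K)\log d$.
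\end{theoremA}

The upper bound in Theorem~\ref{thm:B} is a known consequence of Nikishin's method (compare \cite{AKR}). The new assertion is the lower bound.

We first attach a normed space to any family of almost orthogonal unit vectors $h_i$ in a Hilbert space $H$. To embed it into $L_p$, we extend the Gaussian embedding of $H$ by means of skewed Poisson variables. The $i$th variable has jumps of $M_i$ different dyadic sizes. Its conditional mean is $M_i$ times the Gaussian variable of $h_i$, but its $L_p$-norm stays bounded. Convex combinations of such variables acquire a logarithmic drift, and this normally destroys local convexity. Here the drifts point in the almost orthogonal directions $h_i$, so their sum is bounded.

We then choose the $h_i$ to be random sign vectors. For this choice every linear functional satisfies an inequality between averages of its absolute values. The inequality passes to Banach lattices and shows that the factor $M_i$ cannot be hidden there.

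Three ingredients come from earlier work. The logarithmic drift of skewed sums underlies Kalton's embedding \cite{Kalton81} of Ribe's non-locally convex space \cite{Ribe} into $L_p$. The quotient $X/H$ is a sequence space of the kind introduced by Rosenthal \cite{Ros}. The use of an absolutely summing map onto a Hilbert space as an obstruction to lattice structure goes back to Gordon and Lewis \cite{GL} and Pe\l czy\'nski \cite{Pel}.

Section~\ref{sec:embedding} defines the spaces and embeds them into $L_p$. Section~\ref{sec:obstruction} proves the averaging inequality and Theorem~\ref{thm:A}. Section~\ref{sec:applications} contains the proof of Theorem~\ref{thm:B} and the consequences for Hilbert embeddings and for sketching.

\section{Subspaces of $L_p$ from almost orthogonal vectors}\label{sec:embedding}

\begin{definition}\label{def:system}
An \emph{admissible system} consists of a separable Hilbert space $H$, a finite or countable family $(h_i)_{i\in I}$ of unit vectors in $H$, and integers $M_i\ge4$ such that
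\begin{equation}\label{eq:admissible}
M_iM_j\abs{\ip{h_i,h_j}}\le1\qquad(i\ne j).
\end{equation}
\end{definition}

Fix an admissible system for the rest of this section. Let $c_{00}(I)$ be the space of finitely supported real families, with unit vectors $e_i$. Put
\[
\lambda_i=2^{M_i},\qquad
\norm v_\lambda=\Bigl(\sum_i\lambda_iv_i^2\Bigr)^{1/2},\qquad
\Lambda u=\sum_iM_iu_ih_i .
\]
For $(h,x)\in H\times c_{00}(I)$, define
\begin{equation}\label{eq:norm}
\norm{(h,x)}=\inf\bigl\{\norm{h-\Lambda u}_2+\norm u_1+\norm v_\lambda:\ u,v\in c_{00}(I),\ u+v=x\bigr\}.
\end{equation}
This is a seminorm, and Lemma~\ref{lem:structure} shows that it is a norm. The completion $X$ is called the space \emph{associated with} the system. It is a separable Banach space.

\begin{proposition}\label{prop:embedding}
For every $0<p<1$ there is a constant $K_p$, depending only on $p$, such that the space $X$ associated with any admissible system satisfies $c_p(X)\le K_p$. The map $h\mapsto(h,0)$ is an isometry of $H$ into $X$, and $X/H$ is isomorphic to a subspace of $L_1$.
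\end{proposition}

We shall use stable random variables in the following standard form \cite{BDK,BL}. For $0<p\le2$, let $\theta_p$ have characteristic function $e^{-\abs t^p}$. There is a linear map
\begin{equation}\label{eq:stable}
J_p:L_p\longrightarrow L_0\quad\text{such that $J_pf$ has the law of }\norm f_p\,\theta_p .
\end{equation}
Thus $L_p$ is isomorphic to a subspace of $L_0$. Since $\E\abs{\theta_1}^p<\infty$ for $p<1$, a multiple of $J_1$ is an isometry of $L_1$ into $L_p$.

\subsection{The subspace and the quotient}

For $x\in c_{00}(I)$, let
\[
\norm x_Y=\inf\{\norm u_1+\norm v_\lambda:u+v=x\}.
\]

\begin{lemma}\label{lem:structure}
For all $h\in H$ and $x\in c_{00}(I)$,
\begin{equation}\label{eq:three}
\norm{(h,0)}=\norm h_2,\qquad
\norm{(\Lambda x,x)}\le\norm x_1,\qquad
\norm{(0,x)}\le\norm x_\lambda,
\end{equation}
and
\begin{equation}\label{eq:quotient}
\inf_{h\in H}\norm{(h,x)}=\norm x_Y\ge\norm x_\infty .
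\end{equation}
In particular, \eqref{eq:norm} is a norm, and $X/H$ is the completion of $(c_{00}(I),\norm{\cdot}_Y)$.
\end{lemma}

\begin{proof}
Since $M_i\ge4$, we have $M_i^2\le\lambda_i$. Hence \eqref{eq:admissible} gives
\[
\norm{\Lambda u}_2^2
\le\sum_iM_i^2u_i^2+\sum_{i\ne j}\abs{u_i}\abs{u_j}
\le\norm u_\lambda^2+\norm u_1^2 .
\]
If $u+v=0$, it follows that
\[
\norm{h-\Lambda u}_2+\norm u_1+\norm v_\lambda
\ge\norm{h-\Lambda u}_2+\norm{\Lambda u}_2\ge\norm h_2 .
\]
Taking $u=v=0$ gives the reverse inequality for $\norm{(h,0)}$. The other two estimates in \eqref{eq:three} follow by taking $v=0$ and $u=0$, respectively. For a given decomposition $x=u+v$, the first term in \eqref{eq:norm} vanishes at $h=\Lambda u$. This proves the equality in \eqref{eq:quotient}, and the inequality holds because $\lambda_i\ge1$.
\end{proof}

The next estimate for the quotient is of a familiar type. We include a proof.

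\begin{lemma}\label{lem:quotient}
There is a linear map $S$ from $c_{00}(I)$ to a space of random variables such that
\[
\tfrac13\norm x_Y\le\E\abs{Sx}\le\norm x_Y .
\]
\end{lemma}

\begin{proof}
Let $\tau_i$ be independent variables with values in $\{-1,0,1\}$ and $\PP(\tau_i=1)=\PP(\tau_i=-1)=1/(2\lambda_i)$. Set
\[
Sx=\sum_i\lambda_ix_i\tau_i .
\]
Then $\E\abs{Su}\le\norm u_1$ and $\E\abs{Sv}^2=\norm v_\lambda^2$, which gives the upper bound.

By duality in the finite-dimensional space of families supported on the support of $x$, there is $a\in c_{00}(I)$ with
\[
\norm a_\infty\le1,\qquad\sum_ia_i^2/\lambda_i\le1,\qquad\sum_ia_ix_i=\norm x_Y .
\]
We may assume that $a_ix_i\ge0$ for every $i$. Let $W=\sum_ja_j\tau_j$ and $W_i=W-a_i\tau_i$. By independence and symmetry,
\[
\E(\lambda_i\tau_i\sin W)=\sin(a_i)\,\E\cos W_i,
\qquad
\E\cos W_i\ge1-\tfrac12\E W_i^2\ge\tfrac12 .
\]
Since $x_i\sin a_i\ge\frac56a_ix_i$, we conclude that
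\[
\E\abs{Sx}\ge\E(Sx\cdot\sin W)\ge\tfrac5{12}\norm x_Y. \qedhere
\]
\end{proof}

\subsection{Skewed Poisson sums}

Let $(G(h))_{h\in H}$ be an isonormal process. Thus $G$ is linear and $G(h)$ is a centered Gaussian variable of variance $\norm h_2^2$. Put $\beta_i=G(h_i)$, so that $\E\abs{\beta_i}\le1$. Conditionally on $G$, let
\[
\Pi_{i,s}\qquad(i\in I,\ 1\le s\le M_i)
\]
be independent Poisson variables with means $2^{-s}\abs{\beta_i}$. Define
\begin{equation}\label{eq:zeta}
\zeta_i=\sgn(\beta_i)\sum_{s=1}^{M_i}2^s\,\Pi_{i,s}.
\end{equation}
The variables $\zeta_i$ are conditionally independent given $G$, and
\begin{equation}\label{eq:moments}
\E(\zeta_i\mid G)=M_i\beta_i,\qquad
\Var(\zeta_i\mid G)=\abs{\beta_i}\sum_{s=1}^{M_i}2^s\le2\lambda_i\abs{\beta_i}.
\end{equation}

Their absolutely convex hull is bounded in $L_p$, whatever the size of the $M_i$.

\begin{lemma}\label{lem:hull}
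Let $0<p<1$ and $A_p=4+(1-2^{p-1})^{-1}$. Then
\[
\E\Bigl|\sum_iu_i\zeta_i\Bigr|^p\le A_p\norm u_1^p\qquad(u\in c_{00}(I)).
\]
\end{lemma}

\begin{proof}
Assume that $\norm u_1=1$, and let $i$ range over the support of $u$. Let $m_i$ be the number of integers $s\in\{1,\ldots,M_i\}$ with $2^s\abs{u_i}\le1$. Then
\begin{equation}\label{eq:mi}
m_i\le M_i,\qquad2^{m_i}\abs{u_i}\le1,\qquad
2^s\abs{u_i}>1\quad(m_i<s\le M_i).
\end{equation}
Write $\sum_iu_i\zeta_i=Z_1+Z_2+Z_3$, where
\begin{align*}
Z_1&=\sum_i\ \sum_{m_i<s\le M_i}u_i\sgn(\beta_i)\,2^s\,\Pi_{i,s},\\
Z_2&=\sum_i\ \sum_{1\le s\le m_i}u_i\sgn(\beta_i)\,2^s\bigl(\Pi_{i,s}-2^{-s}\abs{\beta_i}\bigr),\\
Z_3&=\sum_iu_im_i\beta_i=G\Bigl(\sum_iu_im_ih_i\Bigr).
\end{align*}

We begin with the large jumps. The function $t\mapsto t^p$ is subadditive, and $\Pi_{i,s}^p\le\Pi_{i,s}$ because $\Pi_{i,s}$ is a nonnegative integer. Since $\E\Pi_{i,s}\le2^{-s}$, summing a geometric series gives
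\[
\E\abs{Z_1}^p
\le\sum_i\abs{u_i}^p\sum_{s:\,2^s>1/\abs{u_i}}2^{-s(1-p)}
\le\frac{\sum_i\abs{u_i}^p\abs{u_i}^{1-p}}{1-2^{p-1}}
=\frac1{1-2^{p-1}}.
\]

Given $G$, the terms of $Z_2$ are independent and centered. Therefore
\[
\E Z_2^2=\sum_iu_i^2\,\E\abs{\beta_i}\sum_{1\le s\le m_i}2^s
\le\sum_iu_i^2\,2^{m_i+1}\le2 .
\]

The drift $Z_3$ is the only term for which admissibility is needed. By \eqref{eq:mi}, we have $\abs{u_i}m_i^2\le m_i^22^{-m_i}\le2$. Hence \eqref{eq:admissible} gives
\[
\E Z_3^2=\Bigl\|\sum_iu_im_ih_i\Bigr\|_2^2
\le\sum_iu_i^2m_i^2+\sum_{i\ne j}\abs{u_i}\abs{u_j}M_iM_j\abs{\ip{h_i,h_j}}
\le3 .
\]
Thus $\E\abs{Z_2}^p+\E\abs{Z_3}^p\le\sqrt2+\sqrt3<4$, and the lemma follows.
\end{proof}

We use these variables to extend $G$ from $H$ to $X$.

\begin{lemma}\label{lem:extension}
The linear map
\[
T(h,x)=G(h)+\sum_ix_i(\zeta_i-M_i\beta_i)
\]
satisfies $\E\abs{Tz}^p\le3A_p\norm z^p$ for all $z\in H\times c_{00}(I)$ and $0<p<1$.
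\end{lemma}

\begin{proof}
Let $z=(h,x)$ and $x=u+v$. Since $G(\Lambda u)=\sum_iM_iu_i\beta_i$, we have
\[
Tz=G(h-\Lambda u)+\sum_iu_i\zeta_i+\sum_iv_i(\zeta_i-M_i\beta_i).
\]
The first term has second moment $\norm{h-\Lambda u}_2^2$. By \eqref{eq:moments} and conditional independence, the third has second moment at most $2\norm v_\lambda^2$. Lemma~\ref{lem:hull} applies to the second term. Hence
\[
\E\abs{Tz}^p
\le\norm{h-\Lambda u}_2^p+A_p\norm u_1^p+2\norm v_\lambda^p
\le3A_p\bigl(\norm{h-\Lambda u}_2+\norm u_1+\norm v_\lambda\bigr)^p .
\]
Take the infimum over the decompositions of $x$.
\end{proof}

\subsection{Construction of the embedding}

\begin{proof}[Proof of Proposition~\ref{prop:embedding}]
The statements about $H$ and $X/H$ are contained in Lemmas~\ref{lem:structure} and~\ref{lem:quotient}.

Fix $0<p<1$. Compose $S$ with an isometry of $L_1$ into $L_p$, and place the resulting map and $T$ on disjoint measure spaces. We obtain a linear map $U$ from $H\times c_{00}(I)$ into an $L_p$-space with
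\[
\norm{Uz}_p^p=\E\abs{Tz}^p+(\E\abs{Sx})^p\qquad(z=(h,x)).
\]
By Lemmas~\ref{lem:quotient} and~\ref{lem:extension}, and since $\norm x_Y\le\norm z$, we have $\norm{Uz}_p^p\le(3A_p+1)\norm z^p$.

For the lower estimate, choose $x=u+v$ with $\norm u_1+\norm v_\lambda\le2\norm x_Y$, and put $z'=(\Lambda u,x)$. Then
\[
\norm{z'}\le2\norm x_Y\le6\,\E\abs{Sx},\qquad z-z'=(h-\Lambda u,0).
\]
Let $\kappa_p$ be the $p$th absolute moment of a standard Gaussian variable. Since $T$ agrees with $G$ on $H$,
\[
\kappa_p\norm{z-z'}^p=\E\abs{T(z-z')}^p\le\E\abs{Tz}^p+3A_p\norm{z'}^p .
\]
Consequently,
\[
\norm z^p\le\norm{z-z'}^p+\norm{z'}^p
\le\frac1{\kappa_p}\E\abs{Tz}^p+6^p\Bigl(1+\frac{3A_p}{\kappa_p}\Bigr)(\E\abs{Sx})^p .
\]
Both estimates have constants depending only on $p$, and both extend to the completion $X$.
\end{proof}

\section{An averaging inequality and proof of Theorem~A}\label{sec:obstruction}

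A Banach lattice $Z$ is \emph{$q$-concave with constant $C$}, where $1\le q<\infty$, if
\[
\Bigl(\sum_j\norm{z_j}^q\Bigr)^{1/q}\le C\Bigl\|\Bigl(\sum_j\abs{z_j}^q\Bigr)^{1/q}\Bigr\|
\]
for all finite families in $Z$. The space $L_1$ is $1$-concave with constant one. Every Banach lattice of finite cotype is $q$-concave for some finite $q$ \cite[Section~1.f]{LT}.

In this section $k$ is a large integer, and
\begin{equation}\label{eq:parameters}
n=k^{12},\qquad N=n^{5k},\qquad M=\bigl\lfloor\tfrac12k\log_2k\bigr\rfloor,\qquad\lambda=2^M .
\end{equation}
We take $k$ large enough that $4\le M\le k^2$. Note that $\lambda\le k^{k/2}$.

\begin{proposition}\label{prop:obstruction}
For all sufficiently large $k$, there are unit vectors $h_1,\ldots,h_N\in\ell_2^n$ with $\abs{\ip{h_i,h_j}}\le M^{-2}$ for $i\ne j$ and with the following property. Let $E=\R^n\times\R^N$ carry any norm such that
\begin{equation}\label{eq:norm-data}
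\norm{(h,0)}=\norm h_2,\qquad\norm{(Mh_i,e_i)}\le1,\qquad\norm{(0,v)}\le\sqrt\lambda\,\norm v_2
\end{equation}
for all $h$, $i$ and $v$. If $Z$ is $q$-concave with constant $C$, and a linear map $U:E\to Z$ satisfies $\norm z\le\norm{Uz}\le K\norm z$, then
\[
K\ge\frac M{12\,C\sqrt q}.
\]
\end{proposition}

We first choose the vectors $h_i$. We then prove an inequality for a single linear functional on $E$ and transfer it to $Z$.

\subsection{Choice of the sign vectors}

For $B\subset\{1,\ldots,n\}$ and $\sigma\in\{-1,1\}^n$, let $w_B(\sigma)$ be the product of the coordinates of $\sigma$ indexed by $B$. We write $\E_\varepsilon$ for the average over all sign vectors $\varepsilon$ of the appropriate length.

\begin{lemma}\label{lem:signs}
For all sufficiently large $k$, there are $\sigma_1,\ldots,\sigma_N\in\{-1,1\}^n$ such that
\begin{equation}\label{eq:coherence}
\abs{\ip{\sigma_i,\sigma_j}}\le n/M^2\qquad(i\ne j),
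\end{equation}
and such that, for every unit vector $\vartheta\in\ell_2^n$ and every integer $1\le l\le2k$,
\begin{equation}\label{eq:design}
\Bigl|\frac1N\sum_{i=1}^N\ip{\vartheta,\sigma_i}^l-\E_\varepsilon\ip{\vartheta,\varepsilon}^l\Bigr|\le n^{-k}.
\end{equation}
\end{lemma}

\begin{proof}
Choose the $\sigma_i$ independently and uniformly. By Hoeffding's inequality, a given pair violates \eqref{eq:coherence} with probability at most
\[
2\exp\bigl(-n/(2M^4)\bigr)\le2\exp(-k^4/2).
\]
There are fewer than $N^2=\exp(120k\log k)$ pairs. For a given nonempty set $B$, the inequality
\begin{equation}\label{eq:bias}
\Bigl|\frac1N\sum_iw_B(\sigma_i)\Bigr|\le n^{-2k}
\end{equation}
fails with probability at most $2\exp(-Nn^{-4k}/2)=2\exp(-n^k/2)$. There are at most $(n+1)^{2k}$ sets with $\abs B\le2k$. Hence, for large $k$, some choice satisfies \eqref{eq:coherence} for all pairs and \eqref{eq:bias} for all $B$ with $1\le\abs B\le2k$.

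On $\{-1,1\}^n$, the function $\ip{\vartheta,\cdot}^l$ is a linear combination of the $w_B$ with $\abs B\le l$. The absolute values of its coefficients have sum at most $\norm\vartheta_1^l\le n^{l/2}$, and its constant coefficient is $\E_\varepsilon\ip{\vartheta,\varepsilon}^l$. Thus \eqref{eq:bias} implies \eqref{eq:design}.
\end{proof}

Fix such vectors and set $h_i=\sigma_i/\sqrt n$. Let $\mathcal B$ be the family of subsets of $\{1,\ldots,n\}$ with fewer than $k$ elements, so that $\abs{\mathcal B}\le n^k$. For $B\in\mathcal B$, put
\[
y_B=\bigl(w_B(\sigma_i)\bigr)_{i=1}^N\in\{-1,1\}^N .
\]

\subsection{The scalar inequality}

The proof below tests a functional against a sine function. The sine is bounded, and on the vectors $\sigma_i$ it is very close to a polynomial of low degree.

\begin{lemma}\label{lem:scalar}
For all sufficiently large $k$ and all $g\in\R^n$, $\xi\in\R^N$,
\begin{equation}\label{eq:scalar}
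\frac M3\,\frac{\norm g_2}{\sqrt n}
\le\frac1N\sum_{i=1}^N\abs{M\ip{g,h_i}+\xi_i}
+\frac1{\sqrt{\lambda N}}\biggl(\frac1{\abs{\mathcal B}}\sum_{B\in\mathcal B}\abs{\ip{\xi,y_B}}+\norm\xi_2\biggr).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $g\ne0$. Put
\[
\rho=\norm g_2/\sqrt n,\qquad\vartheta=g/\norm g_2,\qquad t_i=\ip{\vartheta,\sigma_i},
\]
so that $\ip{g,h_i}=\rho t_i$. We start from the identity
\begin{equation}\label{eq:test}
\frac{M\rho}N\sum_it_i\sin t_i
=\frac1N\sum_i\bigl(M\ip{g,h_i}+\xi_i\bigr)\sin t_i-\frac1N\sum_i\xi_i\sin t_i .
\end{equation}
The first term on the right is at most the first term on the right of \eqref{eq:scalar}.

We have $\E_\varepsilon\ip{\vartheta,\varepsilon}^2=1$, and the even moments of $\ip{\vartheta,\varepsilon}$ are at most those of a standard Gaussian variable:
\[
\E_\varepsilon\ip{\vartheta,\varepsilon}^{2r}\le1\cdot3\cdots(2r-1)\le2^rr!\qquad(r\ge1).
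\]
Since $t\sin t\ge t^2-t^4/6$ for all real $t$, \eqref{eq:design} gives
\[
\frac1N\sum_it_i\sin t_i\ge1-n^{-k}-\frac{3+n^{-k}}6\ge\frac13 .
\]
So the left side of \eqref{eq:test} is at least $M\rho/3$.

It remains to estimate the last term of \eqref{eq:test}. Write $\sin t=P(t)+R(t)$, where $P$ is the Taylor polynomial of order $k-1$ at zero. Then $\abs{R(t)}\le\abs t^k/k!$ for all real $t$. Applying \eqref{eq:design} with $l=2k$, we obtain, for large $k$,
\[
\frac1N\sum_iR(t_i)^2\le\frac{2^kk!+1}{(k!)^2}\le\frac{2^{k+1}}{k!}\le k^{-k/2}\le\frac1\lambda .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:remainder}
\Bigl|\frac1N\sum_i\xi_iR(t_i)\Bigr|\le\frac{\norm\xi_2}{\sqrt{\lambda N}} .
\end{equation}

Expanding the powers of $\ip{\vartheta,\cdot}$ as in Lemma~\ref{lem:signs}, we can write
\[
\bigl(P(t_i)\bigr)_{i=1}^N=\sum_{B\in\mathcal B}a_By_B,
\qquad
\abs{a_B}\le\sum_{l<k}\frac{n^{l/2}}{l!}\le3n^{k/2}.
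\]
Since $\abs{\mathcal B}\le n^k$ and $9\lambda n^{3k}\le N$, it follows that
\begin{equation}\label{eq:polynomial}
\Bigl|\frac1N\sum_i\xi_iP(t_i)\Bigr|
\le\frac{3n^{3k/2}}N\cdot\frac1{\abs{\mathcal B}}\sum_{B}\abs{\ip{\xi,y_B}}
\le\frac1{\sqrt{\lambda N}}\cdot\frac1{\abs{\mathcal B}}\sum_{B}\abs{\ip{\xi,y_B}} .
\end{equation}
Substituting \eqref{eq:remainder} and \eqref{eq:polynomial} into \eqref{eq:test} proves \eqref{eq:scalar}.
\end{proof}

\subsection{Passage to Banach lattices}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
The bound on $\ip{h_i,h_j}$ is \eqref{eq:coherence}. For $\varepsilon\in\{-1,1\}^n$, $1\le i\le N$ and $y\in\{-1,1\}^N$, define vectors of $E$ by
\[
a(\varepsilon)=\bigl(\varepsilon/\sqrt n,0\bigr),\qquad
b_i=(Mh_i,e_i),\qquad
c(y)=\bigl(0,y/\sqrt{\lambda N}\bigr).
\]
By \eqref{eq:norm-data}, we have $\norm{a(\varepsilon)}=1$, $\norm{b_i}\le1$ and $\norm{c(y)}\le1$.

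Every linear functional on $E$ has the form $\varphi(h,x)=\ip{g,h}+\ip{\xi,x}$. Khintchine's inequalities give
\[
\bigl(\E_\varepsilon\abs{\ip{g,\varepsilon}}^q\bigr)^{1/q}\le\sqrt q\,\norm g_2,
\qquad
\norm\xi_2\le2\,\E_y\abs{\ip{\xi,y}}.
\]
Hence Lemma~\ref{lem:scalar} implies
\begin{equation}\label{eq:average}
\frac M{3\sqrt q}\bigl(\E_\varepsilon\abs{\varphi(a(\varepsilon))}^q\bigr)^{1/q}
\le\frac1N\sum_i\abs{\varphi(b_i)}
+\frac1{\abs{\mathcal B}}\sum_B\abs{\varphi(c(y_B))}
+2\,\E_y\abs{\varphi(c(y))}.
\end{equation}

Both sides of \eqref{eq:average} are continuous positively homogeneous functions of the values of $\varphi$ on a basis of $E$. Krivine's functional calculus \cite[Theorem~1.d.1]{LT} states that an inequality between such functions that holds for real arguments also holds for arguments in a Banach lattice. Thus \eqref{eq:average} is valid in $Z$ with $U$ in place of $\varphi$. When $Z=L_1$, this just means applying \eqref{eq:average} at almost every point.

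Now take norms in $Z$. The right side has norm at most $4K$ by the triangle inequality. By $q$-concavity, the left side has norm at least
\[
\frac M{3C\sqrt q}\bigl(\E_\varepsilon\norm{Ua(\varepsilon)}^q\bigr)^{1/q}\ge\frac M{3C\sqrt q}.
\]
This proves the proposition.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $k_0$ be such that Proposition~\ref{prop:obstruction} holds for $k\ge k_0$. Denote the parameters in \eqref{eq:parameters} by $n_k$, $N_k$ and $M(k)$. Let
\[
H=\Bigl(\bigoplus_{k\ge k_0}\ell_2^{n_k}\Bigr)_{\ell_2},
\qquad
I=\bigsqcup_{k\ge k_0}I_k,\qquad\abs{I_k}=N_k .
\]
For $i\in I_k$, put $M_i=M(k)$, and let $h_i$ be the corresponding vector of Proposition~\ref{prop:obstruction} in the $k$th summand of $H$. Vectors from different summands are orthogonal, so the system is admissible. Let $X$ be the associated space.

By Proposition~\ref{prop:embedding}, $X$ embeds into $L_p$ for $0<p<1$, and by \eqref{eq:stable} it also embeds into $L_0$. The same proposition gives the assertions about $H$ and $X/H$.

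By \eqref{eq:three}, the norm induced by $X$ on the subspace
\[
X_k=\ell_2^{n_k}\times\R^{I_k}
\]
satisfies \eqref{eq:norm-data}. Suppose that $X$ embeds with distortion $K$ into a Banach lattice of finite cotype. This lattice is $q$-concave with some constant $C$ for some $q<\infty$. Proposition~\ref{prop:obstruction} then gives $M(k)\le12KC\sqrt q$ for every $k\ge k_0$. This is impossible, because $M(k)\to\infty$.
\end{proof}

\section{Applications}\label{sec:applications}

In this section, $X$ and $X_k$ are the spaces just constructed. Proposition~\ref{prop:obstruction} with $q=C=1$ gives
\begin{equation}\label{eq:blocks}
c_1(X_k)\ge M(k)/12 .
\end{equation}

\subsection{The sharp finite-dimensional estimate}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $d_k=\dim X_k=n_k+N_k\le2k^{60k}$. Then $\log d_{k+1}\le C_0M(k)$ for an absolute constant $C_0$. If $d_k\le d<d_{k+1}$, let $E$ be a $d$-dimensional subspace of $X$ containing $X_k$. We have $c_p(E)\le K_p$ by Proposition~\ref{prop:embedding}, while \eqref{eq:blocks} gives $c_1(E)\ge(\log d)/(12C_0)$. For $d<d_{k_0}$, any $d$-dimensional subspace of $X$ will do after decreasing $c$, since $c_1(E)\ge1$.

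For the upper bound we follow Nikishin's exhaustion argument. Choose $U:E\to L_p$ with $\norm x\le\norm{Ux}_p\le2K\norm x$, and put $V=J_pU$. Since $E$ is finite dimensional, we may regard $V$ as a random linear functional on $E$. By \eqref{eq:stable}, there are $a,b>0$, depending only on $p$ and $K$, such that
\[
\PP(\abs{Vx}\ge a)\ge\tfrac34\quad(\norm x=1),
\qquad
\PP(\abs{Vx}>b)\le\tfrac1{16}\quad(\norm x\le1).
\]
Let $(x_j)$ be a finite family with $\sum_j\norm{x_j}\le1$. At a point where $\max_j\abs{Vx_j}>b$, at least half of the choices of signs satisfy $\abs{V(\sum_j\varepsilon_jx_j)}>b$. Hence
\begin{equation}\label{eq:maximal}
\PP\bigl(\sup_j\abs{Vx_j}>b\bigr)\le\tfrac18 .
\end{equation}
The same estimate follows for countable families.

Call an event $D$ \emph{bad} if $\PP(D)>0$ and there is $x\in E$ with $\norm x\le\PP(D)$ and $\abs{Vx}>b$ on $D$. A maximal disjoint family of bad events is countable, and its union has probability at most $1/8$ by \eqref{eq:maximal}. Let $\Omega_0$ be the complement of this union. Maximality gives $\PP(\Omega_0\cap\{\abs{Vx}>b\})\le\norm x$ for all $x$. By homogeneity,
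\[
\PP\bigl(\Omega_0\cap\{\abs{Vx}>t\}\bigr)\le b\norm x/t\qquad(t>0).
\]

Let $z_1,\ldots,z_d$ be an Auerbach basis of $E$, and let $\Omega_1$ be the part of $\Omega_0$ on which $\max_l\abs{Vz_l}\le8bd$. Then $\PP(\Omega_1)\ge3/4$, and $\abs{Vx}\le8bd^2\norm x$ on $\Omega_1$. For $\norm x=1$, we obtain
\[
\frac a2\le\int_{\Omega_1}\abs{Vx}\,d\PP
\le b+\int_b^{8bd^2}\frac bt\,dt=b\bigl(1+\log(8d^2)\bigr).
\]
Thus restriction to $\Omega_1$ embeds $E$ into $L_1$ with distortion at most $C(p,K)\log d$.
\end{proof}

\subsection{Embeddings into Hilbert space}

By Schoenberg's theorem \cite{Sch}, for $0<p\le2$ there is a map $F_p:L_p\to\ell_2$ with
\begin{equation}\label{eq:Schoenberg}
\norm{F_p(f)-F_p(f')}_2^2=\norm{f-f'}_p^p .
\end{equation}

\begin{corollary}\label{cor:Hilbert}
The space $X$ has the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For every $0<\alpha<1/2$, the metric space $(X,\norm{x-y}^\alpha)$ admits a bi-Lipschitz embedding into $\ell_2$. In particular, $X$ embeds into $\ell_2$ both uniformly and coarsely.
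\item There is no such embedding for $\alpha=1/2$. In particular, $X$ admits no bi-Lipschitz embedding into $L_1$.
\item The space $\ell_1(X)$ embeds into a Hilbert space neither uniformly nor coarsely.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:A} and \eqref{eq:Schoenberg} with $p=2\alpha$.

For (ii), we use the averaging method of \cite{AMM}. Suppose that $F:X\to\ell_2$ satisfies
\[
a\norm{x-y}\le\norm{F(x)-F(y)}_2^2\le b\norm{x-y}
\]
with $a>0$. Let $\psi(x)$ be an invariant mean of $y\mapsto\norm{F(x+y)-F(y)}_2^2$ over the additive group $X$. Let $\psi_0(x)$ be an invariant mean of $t\mapsto\psi(tx)/t$ over the multiplicative group $(0,\infty)$. Then $\psi_0$ is even, negative definite and positively homogeneous of degree one, and $a\norm x\le\psi_0(x)\le b\norm x$. It is continuous because $\psi_0^{1/2}$ is subadditive.

By L\'evy's representation theorem (see \cite{BDK}), such a function on a finite-dimensional space has the form $\int\abs{\varphi(x)}\,d\mu(\varphi)$, where $\mu$ is a finite measure on the dual sphere. Hence $c_1(X_k)\le b/a$ for all $k$, contrary to \eqref{eq:blocks}. The second assertion of (ii) follows from \eqref{eq:Schoenberg} with $p=1$.

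If (iii) failed, then $\ell_1(X)$ would embed linearly into $L_0$ by \cite{AMM,Ran}. Kalton's theorem \cite{Kalton85} would then embed $X$ into $L_1$.
\end{proof}

By (i) and \cite[Theorem~A]{CWZ}, the space $X$ has Property~(H). Property~(H) was proved in \cite{CW} for separable infinite-dimensional Banach lattices of finite cotype, and Theorem~\ref{thm:A} shows that $X$ is not even a subspace of such a lattice.

\subsection{Sketching}

Andoni, Krauthgamer and Razenshteyn \cite{AKR} proved that a norm whose distances can be estimated within a constant factor from sketches of constant size embeds into $L_p$, for each $p<1$, with distortion independent of the dimension. Their theorem does not extend to $p=1$.

\begin{corollary}\label{cor:sketch}
There are absolute constants $c>0$ and $D<\infty$ such that, for every $d\ge2$, some $d$-dimensional normed space $E$ with $c_1(E)\ge c\log d$ admits a random map $s:E\to\{0,1\}$ satisfying
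\[
\PP\bigl(s(x)\ne s(y)\bigr)\le\tfrac1{10}\quad(\norm{x-y}\le1),
\qquad
\PP\bigl(s(x)\ne s(y)\bigr)\ge\tfrac25\quad(\norm{x-y}\ge D).
\]
\end{corollary}

\begin{proof}
Take $E$ from Theorem~\ref{thm:B}, and choose $U:E\to L_{1/2}$ with $\norm x\le\norm{Ux}_{1/2}\le2K_{1/2}\norm x$. Let $V=J_{1/2}U$, and let $\tau$ be uniform on $[0,2]$ and independent of $V$. For $R>0$, define
\[
s(x)=\lfloor Vx/R+\tau\rfloor\bmod2 .
\]
Then
\[
\PP\bigl(s(x)\ne s(y)\bigr)=\E\dist(r\theta_{1/2},2\mathbb Z),
\qquad r=\norm{U(x-y)}_{1/2}/R .
\]
The right side tends to $0$ as $r\to0$. It tends to $1/2$ as $r\to\infty$, because $\theta_{1/2}$ has a density. Choose first $R$ and then $D$ sufficiently large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM}I.~Aharoni, B.~Maurey and B.~S.~Mityagin, \emph{Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces}, Israel J. Math. \textbf{52} (1985), 251--265.

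\bibitem{AKR}A.~Andoni, R.~Krauthgamer and I.~Razenshteyn, \emph{Sketching and embedding are equivalent for norms}, SIAM J. Comput. \textbf{47} (2018), 890--916.

\bibitem{BL}Y.~Benyamini and J.~Lindenstrauss, \emph{Geometric Nonlinear Functional Analysis}, Vol.~1, American Mathematical Society, Providence, RI, 2000.

\bibitem{BDK}J.~Bretagnolle, D.~Dacunha-Castelle and J.-L.~Krivine, \emph{Lois stables et espaces $L^p$}, Ann. Inst. H. Poincar\'e Sect. B \textbf{2} (1966), 231--259.

\bibitem{CW}Q.~Cheng and Q.~Wang, \emph{On Banach spaces with Kasparov and Yu's Property (H)}, J. Math. Anal. Appl. \textbf{457} (2018), 200--213.

\bibitem{CWZ}Q.~Cheng, Y.~Wang and Y.~Zhang, \emph{Uniform embeddings of Banach space spheres into Hilbert spaces and Property (H)}, arXiv:2610.06543, 2026.

\bibitem{GL}Y.~Gordon and D.~R.~Lewis, \emph{Absolutely summing operators and local unconditional structures}, Acta Math. \textbf{133} (1974), 27--48.

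\bibitem{Kalton81}N.~J.~Kalton, \emph{Sequences of random variables in $L_p$ for $p<1$}, J. Reine Angew. Math. \textbf{329} (1981), 204--214.

\bibitem{Kalton85}N.~J.~Kalton, \emph{Banach spaces embedding into $L_0$}, Israel J. Math. \textbf{52} (1985), 305--319.

\bibitem{KK}N.~J.~Kalton and A.~Koldobsky, \emph{Banach spaces embedding isometrically into $L_p$ when $0<p<1$}, Proc. Amer. Math. Soc. \textbf{132} (2004), 67--76.

\bibitem{KY}G.~Kasparov and G.~Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. \textbf{16} (2012), 1859--1880.

\bibitem{Kol}A.~Koldobsky, \emph{A Banach subspace of $L_{1/2}$ which does not embed in $L_1$ (isometric version)}, Proc. Amer. Math. Soc. \textbf{124} (1996), 155--160.

\bibitem{Kw}S.~Kwapie\'n, \emph{Problem 3}, Studia Math. \textbf{38} (1970), 469.

\bibitem{LT}J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach Spaces II: Function Spaces}, Springer, Berlin, 1979.

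\bibitem{Maurey}B.~Maurey, \emph{Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}, Ast\'erisque \textbf{11} (1974).

\bibitem{Nik}E.~M.~Nikishin, \emph{Resonance theorems and superlinear operators}, Russian Math. Surveys \textbf{25} (1970), no.~6, 125--187.

\bibitem{Pel}A.~Pe\l czy\'nski, \emph{Banach Spaces of Analytic Functions and Absolutely Summing Operators}, CBMS Regional Conference Series in Mathematics, Vol.~30, American Mathematical Society, Providence, RI, 1977.

\bibitem{Ran}N.~L.~Randrianarivony, \emph{Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1315--1317.

\bibitem{Ribe}M.~Ribe, \emph{Examples for the nonlocally convex three space problem}, Proc. Amer. Math. Soc. \textbf{73} (1979), 351--355.

\bibitem{Ros}H.~P.~Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. \textbf{8} (1970), 273--303.

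\bibitem{Sch}I.~J.~Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. \textbf{44} (1938), 522--536.

\end{thebibliography}
\end{document}
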